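\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\ve}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Einstein metrics on stabilized $4$-manifolds]{Hyperbolic cusps and Einstein metrics\\ on stabilized $4$-manifolds}
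\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed oriented smooth $4$-manifold admits an Einstein metric of negative scalar curvature after connected sum with suitably many copies of $\CP$ and $\CPb$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Summary}
Let $M$ be a closed, connected, oriented smooth $4$-manifold, with arbitrary fundamental group, and put
\[
M_{a,b}=M\,\#\,a\CP\,\#\,b\CPb .
\]

\begin{thm}\label{main}
There are integers $a,b\geq0$ and $d\geq1$, with $b-a$ equal to the signature of $M$, such that $M_{a+kd,\,b+kd}$ carries an Einstein metric of negative scalar curvature for every $k\geq0$.
\end{thm}

In particular, if $M$ has signature zero and its universal cover is not spin, then $M\#k(S^2\times S^2)$ is Einstein for infinitely many $k$.

Calderbank and Singer \cite{CS} showed, by a toric construction, that an open $4$-manifold with a complete negative Einstein metric can have a great deal of topology. On closed $4$-manifolds there are obstructions, coming from characteristic numbers, simplicial volume \cite{Be} and Seiberg--Witten theory \cite{Le}. Theorem~\ref{main} says that no obstruction survives stabilization. There is a parallel in conformal geometry: Taubes \cite{Ta} proved that $M_{0,b}$ has an anti-self-dual metric for large $b$. For Einstein metrics, the Hitchin--Thorpe inequality forces us to use both orientations of $\CP$.

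The closest earlier results are those of Ozuch \cite{Oz} and Li and Sun \cite{LS}, who construct positive Einstein metrics on infinitely many simply connected toric $4$-manifolds. For simply connected $M$, the work of Li and Sun gives a positive Einstein metric on some $M_{a,b}$; positive curvature excludes infinite fundamental groups. The known sources of closed negative examples include locally symmetric spaces, K\"ahler geometry, Dehn filling \cite{An,Ba} and branched covers \cite{FP}. None of these allows the fundamental group and fundamental class to be prescribed.

The plan is as follows. In \S\ref{s2} we construct a cusped hyperbolic manifold with a map of degree one to $M$. In \S\ref{s3} we cut and paste it until the kernel of this map on $\pi_1$ is normally generated by curves in the cusps. We then close each cusp with a toric cap which kills two directions, and identify the result with some $M_{a,b}$. In \S\ref{s4} we prove that all such capped manifolds are Einstein, by placing a small Schwarzschild instanton in the core of a long Dehn filling. The estimates needed for this are given in \S\ref{s5}.

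Several ideas are borrowed. The cells of \S\ref{s2} are modelled on the hyperbolization pieces of Charney--Davis \cite{CD} and Ontaneda \cite{On}, and the use of an immersion recalls Kirby's torus trick. Embedding a plumbing in a hyperbolic manifold by reflections follows Scott \cite{Sc} and Martelli--Riolo--Slavich \cite{MRS}. Gaifullin \cite{Ga} proved that every $M$ is dominated by a hyperbolic manifold, but with uncontrolled degree. The colouring of the $24$-cell, and the idea of rewiring cusps by gluing blocks, come from Kolpakov and Martelli \cite{KM}. The filled metric in \S\ref{s4} is Anderson's \cite{An}. Schwarzschild metrics in a periodic background go back to Myers and to Korotkin--Nicolai; see \cite{KRWY}.

\subsection{Notation}
If $N$ is a cusped manifold, $\hat N$ denotes $N$ with a point added at each cusp. On symmetric $2$-tensors we put
\[
L=\nabla^*\nabla-2\mathring R,\qquad \hat h=h-\tfrac12(\tr h)g,\qquad \beta h=-\dv\hat h,
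\]
where $\mathring Rg=\Ric$. We write $\cL$ for the Lie derivative, and $A\lesssim B$ if $A\leq CB$ with $C$ independent of the gluing parameters.

\section{Hyperbolic manifolds mapping onto $M$}\label{s2}

\subsection{The $24$-cell}\label{cell}
Let $P\subset\HH^4$ be the regular ideal $24$-cell. It is right-angled, its reflection group $\Gamma$ has finite index in $O(4,1;\Z)$, and its facets are normal to unit vectors of the lattice \cite{RT}.

The facets are ideal octahedra. Eight of them, written $(i,\sigma)$ with $0\leq i\leq3$ and $\sigma=\pm$, are \emph{blue}. The other sixteen, written $w\in\{\pm\}^4$, are \emph{red} or \emph{green} according to the product of the signs. Blue facets are disjoint, $(i,\sigma)$ meets $w$ if $w_i=\sigma$, and $w$ meets $w'$ if they differ in one place. The ideal vertices are the pairs $\{(i,\sigma),(j,\sigma')\}$ with $i\neq j$. The section at such a vertex is a cube, with these two facets as opposite faces and the four $w$ with $w_i=\sigma$, $w_j=\sigma'$ as the other faces.

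\begin{thm}\label{dom}
There is a connected orientable manifold $N$, finitely covering $\HH^4/\Gamma$, whose cusp sections are tori, and a map $f\colon\hat N\to M$ of degree one.
\end{thm}

Let $G=(\Z/2)^2$, acting on $\R^G=\R^4$ by permuting the coordinates.

\begin{lem}\label{flat}
There is a closed oriented $M'$, with a map of degree one to $M$, such that $M'\setminus\{pt\}$ has an atlas with values in $\R^G$ and transition maps in $G$.
\end{lem}
\begin{proof}
Let $F$ be a connected oriented surface dual to $w_2(M)$. Add copies of $\CP$ or $\CPb$ to $M$, and a projective line to $F$ each time, until $F\cdot F=0$. Replace $F\times D^2$ by $F\times T_0$, where $T_0$ is a torus with a disc removed. This is $M'$. The collapse $T_0\to D^2$ is stably tangential relative to the boundary, so $w_2(M')$ is dual to $F\times\{pt\}$. Thus $w_2(M')=xy$, where $x,y\in H^1(M';\Z/2)$ are pulled back from $T_0/\partial T_0$ and satisfy $x^2=y^2=0$.

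The flat $\R^G$-bundle with holonomy $(x,y)$ has total Stiefel--Whitney class $(1+x)(1+y)(1+x+y)=1+xy$. Oriented bundles of rank $4$ over a $3$-complex are classified by $w_2$, so this bundle is isomorphic to $TM'$ away from a point. By the Gromov--Phillips theorem \cite{Ph}, its zero section over the open manifold $M'\setminus\{pt\}$ is homotopic to a map transverse to the horizontal foliation. This map induces the atlas.
\end{proof}

\subsection{Compact hyperplanes}
Choose a rational orthonormal basis $\mathbf e_0,\dots,\mathbf e_4$ of $\R^{4,1}$, with $\mathbf e_0$ timelike and $\mathbf e_2,\mathbf e_3,\mathbf e_4$ normal to three mutually adjacent facets. Realize $G\subset\Gamma$ as the even sign changes of these three vectors, and put
\[
p=3\mathbf e_0+\mathbf e_1,\qquad n=\tfrac12(\mathbf e_0+3\mathbf e_1)+\mathbf e_2+2\mathbf e_3+4\mathbf e_4 .
\]
The vectors $gn$, $g\in G$, form a basis of $p^\perp$. Let $(\xi_g)$ be the dual basis. The norm of $n$ is $23$, and $-23$ is a square in $\Q_2$. By Witt cancellation, $n^\perp$ is a sum of four squares over $\Q_2$, and so is anisotropic.

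For $I\subsetneq G$, let $V_I\subset\HH^4$ be the subspace through $p$ tangent to the $\xi_g$, $g\in I$. Let $\Gamma_I$ consist of the elements of $\Gamma$ which are congruent to $1$ modulo $3$, preserve $V_I$ and its orientation, and act trivially on its normal space. This group is torsion-free, and by anisotropy it acts cocompactly on $V_I$. Let $\cV_k=\bigcup_{|I|=k}V_I$, divided into orthants.

\subsection{Definition}
For $k\leq3$, a \emph{$k$-system} is a $G$-invariant family of finite covers $S_I$ of $V_I/\Gamma_I$, $|I|\leq k$, such that $S_J$ is embedded in $S_I$ for $J\subset I$, and $S_J\cap S_{J'}=S_{J\cap J'}$. Their union $Z_k$ is assembled like the $k$-skeleton of a torus. Cutting $S_I$ along the smaller $S_J$ gives a \emph{cell} $C_I$, whose faces are arranged like those of a cube. The system is \emph{$R$-thick} if every ball of radius $R$ in the universal cover $\tilde Z_k$ is developed isomorphically onto a ball in a copy of $\cV_k$, placed by an isometry of $\HH^4$ which respects the flat normal framings of the strata.

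Let $K$ be a finite connected cubical complex of dimension at most $k$. Suppose that it is locally a subcomplex of the standard cubulation of $\R^G$, with transition maps in $\Z^G\rtimes G$. Replacing each cube by the corresponding cell gives a complex $K^\sharp$. It has a developing map $\tilde K^\sharp\to\HH^4$ and an orientation-preserving holonomy $\pi_1(K^\sharp)\to\Gamma$.

\begin{lem}\label{qc}
If the system is $R$-thick with $R$ large, the developing map is a bi-Lipschitz embedding, with constant independent of $R$ and $K$. The holonomy is faithful, and its image is torsion-free and convex cocompact.
\end{lem}
\begin{proof}
The angles in $\cV_k$ are fixed, so there is a constant $C$ with two properties. First, orthants within distance $t$ of a point have a common face within distance $Ct$. Second, two points of a union of closed orthants are joined in that union by a path at most $C$ times as long as their distance.

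Hence the cells of $\tilde K^\sharp$ which meet a ball of radius $R/4C^2$ all contain one cell. Since $K$ is locally a subcomplex, the star of that cell is developed injectively, and the ball is developed with distortion at most $C$. Geodesics of $\tilde K^\sharp$ thus become quasi-geodesics on an arbitrarily large scale. By the local-to-global principle in $\HH^4$, they are global quasi-geodesics with uniform constants.

It remains to exclude torsion. An element of finite order fixes a point at bounded distance from $\tilde K^\sharp$, so it has an orbit of bounded diameter in $\tilde K^\sharp$. It preserves the common face of the cells meeting this orbit. That face is convex, so the element fixes a point of it. Being a deck transformation, it is trivial.
\end{proof}

\begin{lem}\label{thick}
There are $R$-thick $3$-systems for every $R$.
\end{lem}
\begin{proof}
We use induction on $k$, starting from a point. Take an $R'$-thick $(k-1)$-system with $R'\gg R$. For $|I|=k$, let $Z_I=\bigcup_{J\subsetneq I}S_J$. By Lemma~\ref{qc}, its group $H_I\subset\Gamma_I$ is convex cocompact and $Z_I$ embeds in $V_I/H_I$. Geometrically finite subgroups of $\Gamma$ are separable \cite{ALR}. So by Scott's criterion \cite{Sc}, the $4R$-neighbourhood of $Z_I$ embeds in a finite cover $S_I$ of $V_I/\Gamma_I$. Intersecting the groups with their $G$-conjugates makes the choice invariant.

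A ball of radius $R$ in $\tilde Z_k$ lies either inside one cell or in a ball of radius $2R$ about a point of a lift $\tilde Z_{k-1}$. In the second case, the embedded neighbourhoods and Lemma~\ref{qc} show that the larger ball meets the lower strata only within distance $CR$ of its centre in $\tilde Z_{k-1}$. There the lower strata are modelled on $\cV_{k-1}$, so the ball is modelled on $\cV_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dom}]
Use the atlas of Lemma~\ref{flat} to pull back a very fine cubulation of $\R^G$. Let $K$ be the $3$-skeleton of a finite connected union of cubes covering the complement of a ball in $M'$. Form $K^\sharp$ from a thick system, and let $H\subset\Gamma$ be its group.

A convex cocompact subgroup is full and relatively quasiconvex. By the core theorem of Sageev and Wise \cite{SW}, applied to the cube complex dual to the tiling, a neighbourhood of $\tilde K^\sharp$ lies in an $H$-invariant convex union $\Omega$ of tiles which is finite modulo $H$. Then $\Omega/H$ is an orientable manifold with right-angled corners and three-coloured boundary. Its cusp sections are finite boxes, since $H$ has no parabolic elements. Double it successively along the red, green and blue boundary. The result $N$ has torus cusps and contains $K^\sharp$.

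A regular neighbourhood $U^\sharp$ of $K^\sharp$ in $N$ is a union of pieces $C_I\times D^{4-|I|}$. They are attached in the same pattern as the handles of a regular neighbourhood $U$ of $K$ in $M'$. Face-preserving maps from cells to cubes, chosen inductively, give a map $(U^\sharp,\partial U^\sharp)\to(U,\partial U)$ of degree one. Each component of $M'\setminus U$ lies in a ball, so the identity of $M'$ is homotopic to a map which factors through $U/\partial U$. The composite
\[
\hat N\to U^\sharp/\partial U^\sharp\to U/\partial U\to M'\to M
\]
has degree one.
\end{proof}

\section{Construction of the closed manifold}\label{s3}

\subsection{Caps}
Let $\Sigma$ be a cusp section of an orientable hyperbolic $4$-manifold. A \emph{plane} in $\Sigma$ is a group of translations $\langle e_1,e_2\rangle\cong\Z^2$ which is normal in $\pi_1(\Sigma)$, with quotient $\Z$ acting on it by $\pm1$. Fill $\Sigma$ with the disc bundle whose boundary circles are the orbits of $e_2$. Its core is a torus or a Klein bottle. Then perform surgery on the circle $e_1$ in the core, with either framing. We call the result a \emph{cap}. It has Euler characteristic $2$ and signature $0$. Its fundamental group is $\pi_1(\Sigma)/\langle e_1,e_2\rangle$, and the projection $\Sigma\to S^1$ extends over it.

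\begin{thm}\label{fill}
Let $W$ be a complete orientable hyperbolic $4$-manifold of finite volume, with a plane and a framing chosen at every cusp. Then the closed manifold obtained by capping the cusps admits an Einstein metric of negative scalar curvature.
\end{thm}

This is proved in \S\S\ref{s4}--\ref{s5}. In the rest of this section we deduce Theorem~\ref{main} from it.

\subsection{Blocks and layers}\label{layers}
All our hyperbolic manifolds are tiled by copies of $P$, glued by isometries which preserve colours. Cutting along the blue facets gives \emph{blocks}. Their boundary components, called \emph{sides}, are totally geodesic. The cusp sections are cut into \emph{strands} $T\times[0,1]$, whose \emph{fibre} $T$ is a torus tiled by squares. We read loops in the dual graph of the tiling.

Let $S$ be a side, and choose one of the three axes of its octahedra. Renumber so that $S$ consists of facets $(0,+)$ and the axis joins the vertices $(1,\pm)$. The faces of the octahedra are labelled by $u\in\{\pm\}^3$, and gluing along the face $u$ is an involution $r_u$ of the set of octahedra. Take one copy of $P$ for each octahedron, and glue the facets $w$ by
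\[
r_{(w_0w_1,\;w_2,\;w_3)} .
\]
Adjacent facets receive adjacent labels, so this defines a block $B$. The following facts are read off from \S\ref{cell}.

(a) The facets $(0,+)$, $(0,-)$, $(1,+)$ and $(1,-)$ form one side each. The first is $S$, the \emph{top}, and the second is the \emph{bottom}. The facets $(2,\pm)$ and $(3,\pm)$ form one side for each cusp of $S$ at the vertex of the same name. We call these sides \emph{ports}.

(b) The strands at the vertices $\{(2,\sigma),(3,\sigma')\}$ are called \emph{thin}. There is one for each edge of $S$ which misses the vertices $(1,\pm)$, and it joins the ports over the two ends of that edge. The fibre of every other strand is a copy of a cusp section of $S$.

(c) The facets $w$ and $(-w_0,-w_1,w_2,w_3)$ give dual edges with the same endpoints, and the resulting loops generate the thin fibres. So, modulo thin fibres, $\pi_1(B)$ is generated by $\pi_1(S)$, and the group of a port is generated by its cusp of $S$.

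(d) Let $T$ be a cusp section of $S$ under a port. Mark those vertices of $T$ which are ends of the edges in (b); they form one class of a chessboard colouring. The port has one octahedron over each square of $T$. The upper face over an edge of the square is glued by reflection across that edge. The lower face beneath it is glued by reflection across the edge which meets it at a marked vertex. Hence an isomorphism of marked, coloured tilings induces an isometry of ports. This isometry preserves the cusps shared with the top and with the bottom, and acts on the thin cusps as it does on marked vertices.

(e) Truncating cusps, there is a map $B\to\hat S$, extending the natural map on the top, which sends each port and each fibre to a point. Indeed, map $P$ to the closed octahedron as follows. The facet $w$ goes into the face with its label, and the facets $(2,\pm)$, $(3,\pm)$ go to the vertices of those names. The section at a thin vertex is projected to the corresponding edge, and every other section goes to the corresponding vertex. These conditions are compatible and their targets are convex.

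The \emph{layer} over $S$ is the double of $B$ along all sides except the top. It has two copies of $S$ as boundary, and can be inserted at $S$.

\begin{prop}\label{route}
There is a connected orientable manifold $W'$, tiled as above, with a map $q\colon W'\to M$ of degree one and a set $\cD$ of torus cusps, such that:
\begin{enumerate}
\item every cusp has linear monodromy $\pm1$ on its fibre, and $q$ maps its section through the base circle;
\item the kernel of $q_*$ on $\pi_1$ is normally generated by the fibres of all the cusps and the groups of the cusps in $\cD$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Routes.} Take $N$ and $f$ from Theorem~\ref{dom}. Each cusp of $N$ is named by an ideal vertex of $P$. Call the name $\{(i,\sigma),(j,\sigma')\}$ a \emph{wall name} if $\{i,j\}$ is $\{0,1\}$ or $\{2,3\}$. Single out one other name as the \emph{base name}, and call the remaining fifteen \emph{block names}.

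A \emph{route} is a cyclic sequence of edges of sides of $N$. Consecutive edges must meet at a cusp of $N$ in one of three ways:
\begin{itemize}
\item[(A)] they end at the same cusp of the same side;
\item[(B)] they end at opposite ends of a strand with a block name;
\item[(C)] they end at cusps of sides which are glued together, with a wall name.
\end{itemize}
The passage from the last edge to the first must be of type (A), at the base name.

In one tile, any two edges of blue facets are connected by passages (A) and (B). Tiles sharing a red or green facet share an edge of a side. Tiles sharing a blue facet are connected by a passage (C). Since closed tiles are simply connected, every conjugacy class in $\pi_1(\hat N)$ is represented by a route. Choose finitely many routes which normally generate $\ker f_*$, and number all their edges consecutively.

\emph{Switching.} For each of these edges insert a layer at its side, with axis missing the edge. On each side, stack the layers so that higher numbers are nearer to the original block.

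Consider a passage between two edges. The ports over their ends are two cross-sections of one cusp of $N$. They are joined by an arc of its base circle, which lies within a stack in case (A), crosses one block in case (B), and crosses one wall in case (C). Identify the two fibres along this arc, and compose with the translation taking the end of the first edge to the end of the second. By (d), this gives an isometry $\iota$ between the ports. Cut along both ports. Use $\iota$ to glue together the two copies which face the arc, and also the two which face away from it. No port is used twice. Let $W'$ be the result of all these switches. It is orientable and connected.

At each cusp of $N$ the arcs are nested or disjoint. Indeed, an arc of type (A) joins adjacent layers, unless it closes a route. A closing arc spans the layers of one route, and occurs only at the base name, where there are no arcs of type (B) or (C). Arcs of type (B) across one block are nested by our ordering of the stacks, and so are arcs of type (C) across one wall. Finally, types (B) and (C) never occur at the same cusp.

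By (e), collapsing the layers gives a map $W'\to\hat N$ of degree one. Let $q$ be its composite with $f$.

\emph{The cusps.} Each cusp of $N$ is split into pieces whose monodromy is a translation. The other cusps which are not thin are doubles, or pass once through $\iota$ and once through $\iota^{-1}$. So all these cusps are tori. The monodromy of a thin cusp preserves colours and orientation, so its linear part is $\pm1$. This proves (1).

The thin strands over the edges of a route are now joined in sequence. Follow one of them once around. Three signs arise: we return to the same or the other half of the first layer, and the red and green directions in the fibre are each preserved or reversed. The last two signs are the holonomies of the co-orientations of the red and green faces along the route, with parallel transport in the cusps.

Suppose that we lengthen the route by going around a red face of a side. This does not change its class in $\pi_1(\hat N)$. It adds three passages of type (A), each of which exchanges the halves. It preserves the red co-orientation, and reverses the green one at each of the three vertices. A green face has the analogous effect. We may therefore choose the routes so that the first two signs are positive, and then the third is positive by orientability. Each route now yields a thin torus cusp whose base circle follows it once. Let $\cD$ consist of these cusps and all those which are not thin.

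\emph{The group.} Let $Q$ be the quotient of $\pi_1(W')$ by the subgroups in (2), all of which lie in $\ker q_*$. By (c), ports are trivial in $Q$, and each half of a layer contributes only loops of its side. The two halves contribute the same loops, since they are glued along the bottom. The cusps through the bottom show that crossing any unswitched side of $B$, other than the top, is homotopic to crossing the bottom. So there is a homomorphism $\pi_1(N)\to Q$, and $Q$ is generated by its image and the crossings of the switched ports.

Take the switches at a cusp of $N$ from the innermost outwards. The piece of the cusp closed up along the arc crosses one of the two new gluings once, and otherwise only gluings already dealt with. Hence this crossing is homotopic in $Q$ to the path along the arc. The cusp through the bottoms of the two layers shows the same for the other new gluing. The last remaining piece of the cusp then kills its original base circle.

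Thus $\pi_1(\hat N)$ maps onto $Q$, and each route maps to the base circle of its thin cusp, which is trivial. The composite with $q_*$ is $f_*$, which is onto because $f$ has degree one. Therefore $q_*\colon Q\to\pi_1(M)$ is an isomorphism.
\end{proof}

\subsection{Units}
A cap kills only two directions, so one more step is needed. Take a layer over a side $S$. Its \emph{internal} cusps, those which miss the top, are tori. Cap the thin ones, and those named
\[
\{(0,-),(1,\pm)\},\qquad\{(1,+),(2,\pm)\},\qquad\{(1,-),(3,\pm)\},
\]
using the fibre as plane. Cap the other internal cusps with $e_2$ the base circle and $e_1$ a primitive element of the fibre. Truncate the remaining cusps, and call the resulting compact manifold a \emph{unit} $A$. Each internal cusp is sent by (e) to a vertex or an edge, so the collapse extends to $A\to\hat S$.

This map is an isomorphism on $\pi_1$. By (c), the first family of caps reduces each half to $\pi_1(S)$, and it also kills every cusp of $S$. The second family identifies the crossing of each port with that of the bottom, and the crossings of the sides $(1,\pm)$ with those of ports.

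In the second family, the circles $e_1$ are already null-homotopic before their surgeries. So we can choose the framings so that $A$ has a connected summand $\CP\#\CPb$.

\begin{lem}[cf.\ Kreck \cite{Kr}]\label{stable}
Let $A$, $A'$ be compact connected oriented $4$-manifolds with the same, possibly empty, boundary. Suppose that they have maps to a complex $K$ which agree on the boundary and induce isomorphisms on $\pi_1$, and that $A\cup-A'$ represents zero in $H_4(K;\Z)$. Then $A\#\Pi\cong A'\#\Pi'$ relative to the boundary, for some connected sums $\Pi$, $\Pi'$ of copies of $\CP$ and $\CPb$.
\end{lem}
\begin{proof}
Since $\Omega_4(K)=H_4(K)\oplus\Z$, after adding copies of $\CP$ or $\CPb$ there is a bordism over $K$, relative to the boundary. Surgery on circles makes its fundamental group equal to $\pi_1(K)$. Handle trading then leaves only $2$- and $3$-handles, attached to the respective ends along null-homotopic circles. The middle level is the connected sum of either end with $S^2$-bundles over $S^2$. These bundles dissolve after adding one $\CP$.
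\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Insert a unit at every side of $W'$. This has the effect on $\pi_1$ of killing all the fibres. Cap each cusp in $\cD$ using a plane which maps onto its base circle, and each other cusp of $W'$ using its fibre. Call the resulting closed manifold $X_0$.

The map $q$ extends over the units, through $\hat S$, and over each cap, through a circle or a disc. By Proposition~\ref{route}, the extension $X_0\to M$ has degree one and is an isomorphism on $\pi_1$.

Let $X_k$ be obtained by inserting $k$ further units at one side $S$. It has the same properties, and it is Einstein by Theorem~\ref{fill}. The $\eta$-invariants of our cusp sections vanish, so the cusped manifolds have signature zero \cite{LR}. Hence so does $X_k$. Also $\chi(X_{k+1})-\chi(X_k)=2d$ is a positive constant.

Let $A_2$ be the union of two consecutive units. Both $A$ and $A_2$ map to the $3$-complex $\hat S$ by $\pi_1$-isomorphisms, and they have the same boundary. By Lemma~\ref{stable}, $A_2\#\Pi\cong A\#\Pi'$. If $k\geq k_0$ is large, the other units of $X_{k+1}$ contain a summand $\Pi$. So $X_{k+1}$ is obtained from $X_k$ by replacing a summand $\Pi$ with $\Pi'$. Comparing signatures and Euler characteristics gives
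\[
X_{k+1}\cong X_k\,\#\,d(\CP\#\CPb)\qquad(k\geq k_0).
\]
Finally, Lemma~\ref{stable} with $K=M$ gives $X_{k_0}\#\Pi_1\cong M\#\Pi_1'$. For large $k$, the manifold $X_k$ is the sum of $X_{k_0}\#\Pi_1$ and further copies of $\CP$ and $\CPb$. It is therefore of the form $M_{a,b}$.
\end{proof}

\section{An Einstein metric on the capped manifold}\label{s4}

\subsection{Dehn filling}
Let $j$ be a large integer, and put $\delta=1/j$, $\ve=\delta^2$ and $\lambda=\log j$. We write $\eta$ for any quantity of the form $\lambda^C\delta^{1/2}$.

In each cusp let $v=e_1+je_2$ or $e_1+(j+1)e_2$. The torus defined by the plane acts on the cap, up to sign if the monodromy is $-1$. In the description of Orlik and Raymond \cite{OR}, the orbit space is an annulus whose inner boundary consists of two edges, with isotropy $e_2$ and $v$. The parity of the coefficient in $v$ determines the framing of the surgery, and we choose it accordingly. Exchanging the roles of the two edges, we see that the cap is also obtained by filling along $v$ and performing surgery on an orbit of $e_2$.

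The metric
\begin{equation}\label{sol}
V^{-1}dr^2+V\,d\theta^2+r^2(d\tau^2+dz^2),\qquad V=r^2-r^{-1},\quad r\geq1,
\end{equation}
has $\Ric=-3g$ and is smooth if $\theta$ has period $4\pi/3$. Rotate and rescale the flat cusp section so that $v=\frac{4\pi}3\partial_\theta$ and the plane is $z=0$. The cusp group then acts freely on \eqref{sol}. A fixed compact part of the cusp corresponds to $r\asymp j$, where \eqref{sol} differs from the hyperbolic metric by $O(\delta^3)$. Interpolating there gives a closed manifold with a metric $g_0$ of bounded curvature. The tensor $\Ric g_0+3g_0$ is $O(\delta^3)$, with its derivatives, and is supported in that compact part.

Let $\rho$ be the distance from the core $r=1$. The element $e_2$ is the time-one flow of $\mu\partial_\theta+\nu\partial_\tau$, where $|\mu|\asymp\delta$ and $|\nu|\asymp\ve$. This defines a free circle action, up to sign, with orbits of length
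\[
\ell=(\mu^2V+\nu^2r^2)^{1/2}.
\]
The period in $z$ is comparable to $\delta$. On $\rho\leq4\delta$ we have $\ell\asymp\ve$, and the quotient has bounded geometry at scale $\delta$. Moreover, for some $c>0$,
\begin{equation}\label{well}
\ell^2|_{\rho=\delta}\geq\ell^2|_{\rho=0}+c\,\ve^2 .
\end{equation}
Near an orbit $x$ with $\rho\leq\delta$, take normal coordinates $u\in\R^3$ on the quotient, with $|u|\leq c_0\delta$, and a radial gauge for the fibre coordinate $t\in\R/\Z$. Then
\[
g_0=g_\flat+k_1,\qquad g_\flat=\ell(x)^2dt^2+|du|^2,
\]
where $|k_1|\lesssim|u|/\delta$ and $|\nabla^ik_1|\lesssim\delta^{-i}$.

\subsection{Definition of $g_x$}
The Riemannian Schwarzschild metric $g_S$ on $\R^2\times S^2$, of mass $m=\ell/8\pi$, has the form $g_\flat+k_2$ in isotropic coordinates, where
\[
k_2=\frac{2m}{|u|}\bigl(|du|^2-\ell^2dt^2\bigr)+O(m^2/|u|^2).
\]
Let $\chi_1$ rise from $0$ to $1$ on $\ell\leq|u|\leq2\ell$, and let $\chi_2$ fall from $1$ to $0$ on $c_0\delta/2\leq|u|\leq c_0\delta$. Replace $g_0$ by $g_\flat+\chi_1k_1+\chi_2k_2$, completed by $g_S$ at the centre. Do this at one orbit in each cusp. We obtain metrics $g=g_x$ on the capped manifold, where $x$ ranges over a compact manifold with boundary $\mathcal O$, the product of the orbit spaces $\{\rho\leq\delta\}$.

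Let $s$ be a smooth function comparable to $\ve$ plus the distance from the chosen orbits, cut off at $1$. The curvature of $g$ is $O(s^{-2})$. Let $\|\cdot\|_{k,\alpha}$ denote H\"older norms at scale $s$, measured in local covers. \emph{All integrals are taken against $\ve^{-2}d\mathrm{vol}$.} Write $\|\cdot\|$ for the $L^2$ norm, put $\|h\|_+^2=\|\nabla h\|^2+\|h\|^2$, and let $\|\cdot\|_-$ be the dual norm. Define
\[
\|h\|_\cX=\|h\|_{2,\alpha}+\|h\|_+,\qquad\|\phi\|_\cY=\|s^2\phi\|_{0,\alpha}+\|\phi\|_- .
\]
We shall prove in Lemma~\ref{hardy} that
\begin{equation}\label{H}
\|h/s\|\lesssim\lambda\|h\|_+ .
\end{equation}

Put $E=\Ric g+3g$. On $s\lesssim\delta$, the error comes from the cut-offs, the term $3k_2$, and products of $k_1$ with $k_2$. All of these are $O(\delta/s^2)$. Since $\int_{s\lesssim\delta}s^{-2}\lesssim\delta^{-1}$, it follows that $\|E\|_\cY\lesssim\eta$.

Let $x_1,x_2,x_3$ be the harmonic functions on the Schwarzschild manifold asymptotic to the $u_i$. The tensors $\kappa_i=\ell\nabla^2x_i$ are trace-free, divergence-free and $O(\ve^2/s^2)$, and they satisfy $L\kappa_i=0$. Put $\omega_i=\ell^{-2}\chi\kappa_i$, where $\chi$ is a fixed radial bump function supported in $|u|\leq\ell$. There are three of these for each cusp, and the matrix $\langle\omega_i,\kappa_k\rangle$ is uniformly positive definite. We write $\omega_a=\sum a_i\omega_i$. The following is proved in \S\ref{s5}.

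\begin{prop}\label{lin}
For large $j$ and every $\phi\in\cY$, there is a unique pair $(h,a)$ with $\langle h,\omega_i\rangle=0$ for all $i$ and $Lh=\phi+\omega_a$. It satisfies $\|h\|_\cX+|a|\lesssim\lambda\|\phi\|_\cY$.
\end{prop}

Let $\cS(g)=\int(\Scal+6)$. Its critical points are the metrics with $\Ric=-3g$.

\begin{lem}\label{action}
Uniformly in $x$, we have $\cS(g_x)=\cS(g_0)-\ve^{-2}\sum\ell(x)^2+o(1)$, the sum being over the cusps.
\end{lem}
\begin{proof}
Put $s_0=\delta^{3/2}$. Since $E=O(\delta/s^2)$, the region $|u|\leq s_0$ contributes $O(\delta^{1/2})$ for either metric. Outside it, $g_x=g_0+k$ with $k=\chi_2k_2$. The terms quadratic in $k$ contribute $O(\ve/s_0)$. As $g_0$ is Einstein on the support of $k$, the linear term is the divergence of $\dv k-d\tr k$. On $|u|=s_0$ the radial component of this form is $2m\,s_0^{-2}(1+o(1))$. Its flux is therefore $8\pi m\ell(1+o(1))=\ell^2(1+o(1))$, and it enters with a minus sign.
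\end{proof}

\begin{proof}[Proof of Theorem~\ref{fill}]
\emph{Reduction.} Consider
\[
\cA_x(h)=\cS(g+h)-\tfrac12\|\beta h\|^2,
\]
where $\beta$ and the norm are those of $g=g_x$. Write $d\cA_x|_h(k)=-\langle\Phi(h),\hat k\rangle$. The usual formula for the variation of the Ricci tensor gives
\[
\Phi(h)=E+\tfrac12Lh+\mathcal N(h).
\]
Here $\mathcal N(h)$ consists of terms $E*h$, $h*\nabla^2h$, $\nabla h*\nabla h$ and $\mathrm{Rm}*h*h$, with coefficients smooth in $h$. Integrating by parts once and using \eqref{H}, we find, for small $h$ and $h'$,
\[
\|\mathcal N(h)-\mathcal N(h')\|_\cY\lesssim\lambda^2(\delta+\|h\|_\cX+\|h'\|_\cX)\|h-h'\|_\cX .
\]
By Proposition~\ref{lin} and the contraction principle, there are $h=h_x$ and $a=a(x)$, depending smoothly on $x$, with
\[
\Phi(h)=\omega_a,\qquad\langle h,\omega_i\rangle=0,\qquad\|h\|_\cX\lesssim\eta .
\]
The tensor $h$ is smooth by elliptic regularity. The function $F(x)=\cA_x(h_x)$ equals $\cS(g_x)+O(\eta^2)$. By Lemma~\ref{action} and \eqref{well}, $F$ attains its maximum at an interior point of $\mathcal O$. We fix this point.

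\emph{The gauge.} Put $b=\beta h$. Since $\omega_a$ is trace-free, for every $k$ we have
\begin{equation}\label{dS}
d\cS_{g+h}(k)=-\langle\omega_a,k\rangle+\langle b,\beta k\rangle .
\end{equation}
The left side vanishes for $k=\cL_b(g+h)$. Now $\beta\cL_bg=(\nabla^*\nabla-\Ric)b$, and by \eqref{H} the terms involving $E$ and $\cL_bh$ are $O(\eta\|b\|_+^2)$. As $\|\omega_i\|\lesssim\ve^{-1}$, we obtain
\begin{equation}\label{b}
\|b\|_+\lesssim|a|/\ve .
\end{equation}
So if $a=0$, then $b=0$, and $g+h$ is Einstein by \eqref{dS}.

\emph{Vanishing of $a$.} Move the orbit in one cusp in the direction $\partial/\partial u_i$, and let a dot denote $\ell$ times the derivative. Identify the nearby manifolds by diffeomorphisms which are the identity for $|u|\geq4\ell$ and match the Schwarzschild parts by a homothety for $|u|\leq3\ell$. Then $\dot g$ is supported in $s\lesssim\delta$, and
\[
\dot g=-\chi_2\cL_Zg_S+O(\delta\ve/s),
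\]
where the vector field $Z$ equals $\ell\,\partial/\partial u_i$ for $|u|\geq4\ell$. In particular $\dot g=O(\ve^2/s^2)$. These estimates hold with scaled derivatives.

Differentiating $\langle h,\omega_k\rangle=0$ gives $\langle\dot h,\omega_k\rangle=O(\eta)$. Hence $d\cA_x(\dot h)=O(\eta|a|)$. The variation of $\|\beta h\|^2$ with $h$ held fixed is bounded by a multiple of $\eta\int|b|\,\ve^2s^{-3}$. By \eqref{H} and \eqref{b}, this is also $O(\eta|a|)$. Since $\dot F=0$, we conclude that
\[
d\cS_{g+h}(\dot g)=O(\eta|a|).
\]

The vector field $Y=\chi_2(Z-\ell\nabla x_i)$ is $O(\ve^2/s)$. By diffeomorphism invariance we may replace $\dot g$ by
\[
\dot g+\cL_Y(g+h)=-2\chi_2\kappa_i+k',\qquad k'=O(\delta\ve/s+\eta\ve^2/s^2),
\]
where $k'$ is supported in $s\lesssim\delta$. Then $\|k'\|\lesssim\eta\ve$, so $k'$ contributes $O(\eta|a|)$ to \eqref{dS}. Also $\beta(\chi_2\kappa_i)=O(\delta\ve/s^2)$, because $\kappa_i$ is trace-free and divergence-free for $g_S$. By \eqref{H} and \eqref{b}, its pairing with $b$ is $O(\eta|a|)$.

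We are left with $\langle\omega_a,\kappa_i\rangle=O(\eta|a|)$ for every $i$ and every cusp. For large $j$ this forces $a=0$. The proof is complete, given the results of the next section.
\end{proof}

\section{Estimates}\label{s5}

\begin{lem}\label{hardy}
For any function $\psi$ we have $\|\psi/s\|\lesssim\lambda\|\psi\|_+$. In each cap there is a constant $\bar\psi$ with
\[
|\bar\psi|\lesssim\eta\|\psi\|_+,\qquad\int_{s\lesssim\delta}(\psi-\bar\psi)^2s^{-2}\lesssim\|\psi\|_+^2 .
\]
\end{lem}
\begin{proof}
For $2\delta\leq\rho\leq1$, the level sets of $\rho$ have area comparable to $\ve\delta\rho$. Integrating inwards from $\rho\asymp1$ and using Cauchy--Schwarz, we see that the mean of $\psi^2$ over each of them is $O(\lambda\delta\|\psi\|_+^2)$. This gives the first inequality on $\rho\geq2\delta$. It also bounds the mean $\bar\psi$ of $\psi$ over $2\delta\leq\rho\leq3\delta$. The Poincar\'e inequality at scale $\delta$ and the three-dimensional Hardy inequality in $|u|$ give the last estimate. Together with the bound on $\bar\psi$, this implies the first inequality on $\rho\leq2\delta$.
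\end{proof}

Taking $\psi=|h|$ proves \eqref{H}.

\begin{lem}\label{garding}
There is a constant $R$ such that, for large $j$,
\[
\|h\|_+^2\lesssim\langle Lh,h\rangle+C\int_{s\leq R\ve}s^{-2}|h|^2 .
\]
\end{lem}
\begin{proof}
We first show that $\|h\|_+^2\lesssim\langle Lh,h\rangle$ for the metric $g_0$. Up to errors $O(\delta^3\|h\|_+^2)$, the operator $L$ respects the trace decomposition and acts on the trace by $\nabla^*\nabla+6$. For trace-free $h$, Koiso's Weitzenb\"ock formula \cite[Ch.~12]{Be} gives, with the same error,
\[
\langle Lh,h\rangle\geq3\|h\|^2-\langle\mathring Rh,h\rangle .
\]
The sectional curvatures of \eqref{sol} are $-1+r^{-3}$ in the $(r,\theta)$ and $(\tau,z)$ planes, and $-1-\frac12r^{-3}$ in the mixed planes. So $\mathring R\leq1+2r^{-3}$ on trace-free tensors, while $\mathring R=1$ on the hyperbolic part. Thus $\langle Lh,h\rangle$ controls $\int\min(\rho,1)^2|h|^2$. Also $\|\nabla h\|^2\leq\langle Lh,h\rangle+C\|h\|^2$. Integrating the divergence of $|h|^2\rho\nabla\rho$, cut off near $\rho=1$, gives
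\[
\|h\|^2\lesssim t\|\nabla h\|^2+t^{-1}\int\min(\rho,1)^2|h|^2\qquad(0<t<1).
\]
Taking $t$ small proves the claim.

If $h$ is supported in $s\geq R\ve/2$, the quadratic forms for $g_x$ and $g_0$ differ by at most a multiple of
\[
\int_{s\lesssim\delta}\bigl(\ve s^{-1}|\nabla h|^2+\ve s^{-3}|h|^2\bigr).
\]
By Lemma~\ref{hardy}, this is $O(R^{-1}+\eta)\|h\|_+^2$, and it can be absorbed. For general $h$, use a partition of unity whose derivative is supported in $R\ve/2\leq s\leq R\ve$.
\end{proof}

\begin{lem}\label{schw}
On the Schwarzschild manifold, with area radius $r$, suppose that $Lh=0$ and $\int(|\nabla h|^2+r^{-2}|h|^2)<\infty$. Then $h$ is a linear combination of the $\kappa_i$.
\end{lem}
\begin{proof}
Elliptic estimates give $\nabla^kh=O(r^{-1/2-k})$. Hence $\tr h$ and $\dv h$, which are harmonic, vanish, and $h$ solves the linearized Einstein equation. The part of $h$ with zero average over the circle decays faster than any power of $r$. Expanding the rest on $\R^3$ gives $h=h_1/r+O(r^{-3/2})$, with $h_1$ constant. The divergence and trace conditions force $h_1=0$.

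We may assume that $h$ has a fixed degree $l$ and parity in spherical harmonics. We use the Regge--Wheeler--Zerilli theory in the covariant form of \cite{ST,KI}. Its identities are local and do not depend on the signature. They give the following two facts.
\begin{itemize}
\item If $l\geq2$, there is a function $\Psi$ on the orbit plane $\R^2$, bounded by a multiple of $r\sum_{k\leq3}r^k|\nabla^kh|$, which satisfies $\Delta\Psi=V_l\Psi$ with $V_l>0$. If $\Psi=0$, then $h$ is locally pure gauge.
\item If $l\leq1$, then $h$ is locally pure gauge, up to a variation of the mass when $l=0$, or of the angular momentum when $l=1$ and the parity is odd.
\end{itemize}

In the first case $\Psi\to0$ at infinity, so $\Psi=0$ by the maximum principle. The variation of the mass $\frac r2(1-|\nabla r|^2)$ is $O(r^{-1/2})$, and so is zero. In the odd case with $l=1$, the tensor $h$ is $r^2$ times the product of a $1$-form $\alpha$ on $\R^2$ with a Killing form of $S^2$, and the angular momentum is the constant $r^4{*d\alpha}$. Since $\alpha=O(r^{-5/2})$, Stokes' theorem shows that this constant vanishes.

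So $h$ is locally pure gauge. As the manifold is analytic and simply connected, $h=\cL_Yg_S$ globally. The gauge conditions give $\nabla^*\nabla Y=0$. Moreover
\[
\nabla^2Y=O(r^{-5/2})+O(r^{-3})Y .
\]
Integrating along rays, we find that $Y=O(r)$ and that $\nabla Y$ tends to a constant skew matrix. By periodicity, this matrix has no component along the circle. After subtracting a rotational Killing field we may assume that it is zero. Integrating again shows that $Y$ has a limit at infinity. After subtracting a combination of $\partial_t$ and the $\nabla x_i$, we have $Y\to0$. Since $|Y|$ is subharmonic, $Y=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lin}]
We claim that $\|h\|_++|a|\lesssim\|\phi\|_-$. Otherwise there is a sequence with $j\to\infty$, $\|h\|_++|a|=1$ and $\|\phi\|_-\to0$. Rescale each cap by $\ve^{-1}$ about the chosen orbit. A subsequence of $h$ converges, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, to a tensor $h_\infty$ on a Schwarzschild manifold. By Lemma~\ref{hardy}, $\nabla h_\infty$ and $h_\infty/r$ are square integrable. Also $Lh_\infty=\omega_{a_\infty}$ and $\langle h_\infty,\omega_i\rangle=0$. Pairing the equation with the $\kappa_i$ gives $a_\infty=0$, and then $h_\infty=0$ by Lemma~\ref{schw}. Now Lemma~\ref{garding} gives $\|h\|_+\to0$, a contradiction. The problem has index zero, so existence and uniqueness follow.

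Balls of radius comparable to $s$ have unnormalized volume at least $c\ve^2s^2$. Indeed, their volume is comparable to $\ve s^3$ for $s\leq\delta$, and is at least $c\ve\delta s^2$ elsewhere. The mean value inequality, which needs only the lower Ricci bound at scale $s$, therefore gives
\[
\sup|h|\lesssim\sup s^2|Lh|+\|h/s\| .
\]
The proposition follows from \eqref{H} and the Schauder estimates in local covers.
\end{proof}

\subsection{Remark}
The proof gives no bound for $a$ and $b$, because it uses subgroup separability and stable diffeomorphism. It does not show that all large $a$, $b$ with $b-a$ equal to the signature can occur. Nor does it decide whether a spin manifold becomes Einstein after connected sum with copies of $S^2\times S^2$ alone. For non-zero signature, that would need different cusps or caps.

\end{document}
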